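\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\shd}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ms}{\mu\mathrm{supp}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Automatic constructibility of sheaves on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Constructible sheaves and perverse sheaves on a complex manifold are defined by means of analytic stratifications. We show that the stratification need not be assumed.

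Let $F$ be a complex of sheaves of vector spaces with finite-dimensional cohomology on each compact subanalytic set. We first prove that $F$ is $\C$-constructible as soon as its micro-support is $\C^\times$-conic. We then prove that $F$ is perverse, and in particular constructible, if and only if it satisfies the relative Andreotti--Frankel vanishing theorem and its dual.

For sheaves of spectra or of modules, we also characterize constructibility by the Hausdorff measure of the micro-support. It follows that the direct image of the constant sheaf by a proper pseudo-holomorphic map, from any almost complex manifold to a complex manifold, is $\C$-constructible.
\end{abstract}

\section{Introduction}
The micro-support of a sheaf is due to Kashiwara and Schapira (see~\cite{KS90}). Robalo and Schapira~\cite{RS18} made it available for unbounded complexes and for stable coefficients. It is defined for every sheaf, however irregular. Yet the criteria by which it recognizes constructible sheaves assume analytic geometry from the start. By~\cite[Th.~8.5.5]{KS90}, a sheaf on a complex manifold is $\C$-constructible if its micro-support is $\C^\times$-conic \emph{and the sheaf is already $\R$-constructible}. Likewise, perverse sheaves are characterized by Artin vanishing~\cite[\S4.1]{BBD82}, or by microlocal purity~\cite[Th.~10.3.12]{KS90}, only among constructible complexes. For arbitrary sheaves one has the involutivity theorem~\cite[Th.~6.5.4]{KS90} and its refinement~\cite{GV22}, and these give no regularity.

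Our aim is to deduce the analytic structure from cohomological conditions. Let $X$ be a complex manifold of dimension $n\geq1$. Call a complex of sheaves of vector spaces \emph{finite} if its total cohomology on every compact subanalytic set is finite-dimensional. In \S\ref{sect:criteria} we prove three criteria.
\begin{enumerate}
\item A complex is $\C$-constructible if and only if it is finite and its micro-support is $\C^\times$-conic (Theorem~\ref{th:conic}).
\item A complex $F$ is a perverse sheaf if and only if it is finite and
\[
H^j(K,L;F)=0\ \ (j>0),\qquad H^j_c(V\setminus U;F)=0\ \ (j<0)
\]
for all polynomially convex compact sets $L\subset K$ and open sets $U\subset V$ in holomorphic charts (Theorem~\ref{th:perv}). This is a converse to the vanishing theorems of~\cite{AF59,AN62} and of Artin. It defines perverse sheaves without any stratification.
\item Under a weaker finiteness condition, a sheaf of spectra or of modules is $\C$-constructible if and only if the image of its micro-support in the projective cotangent bundle has zero $(2n-1)$-dimensional Hausdorff measure (Theorem~\ref{th:measure}). This threshold is sharp.
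\end{enumerate}
The last criterion applies to maps which are merely $C^\infty$. If $f\colon M\to X$ is proper and every differential of $f$ has a complex subspace as its image, then the cohomology of the fibers of $f$ is finitely generated and locally constant along a complex analytic stratification (Corollary~\ref{cor:maps}). For pseudo-holomorphic maps with closed source, the analyticity of the image was known~\cite[Prop.~2.2]{CZ20}.

The three proofs follow the same plan. In \S\ref{sect:transform} we push the sheaf forward by all polynomials of degree at most $3$ and obtain a family of sheaves on $\C$. In \S\ref{sect:analytic} we show that if enough members of such a family have small singular sets, then the singular points are finite in number and depend in a Lipschitz way on the polynomial. The dependence is then holomorphic, because a Veronese variety has no three collinear points.

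Some of the tools are known. Radon transforms were applied to characteristic varieties by Brylinski~\cite{Br86}, and combined with Veronese embeddings by Beilinson~\cite{Be16}, in both cases for constructible objects. Lemma~\ref{le:transport} is a stability statement in the spirit of~\cite{KS18}. The splitting used in Lemma~\ref{le:count} is that of Picard--Lefschetz theory (see~\cite{GMV96}).

\section{The polynomial transform}\label{sect:transform}

\subsection{On micro-supports}
Throughout, $\shd$ is either the $\infty$-category of spectra or the derived $\infty$-category of a commutative Noetherian ring $\cor$. A sheaf means a sheaf with values in $\shd$. All functors are derived and no boundedness is assumed. We write $\Gamma(A,B;F)$ for the fiber of $\Gamma(A;F)\to\Gamma(B;F)$, and $F_Z$ for the extension by zero of $F|_Z$.

For $M\in\shd$, let $\ell(M)$ be the supremum of the $j$ such that a sum of $j$ non-zero objects is a retract of $M$. It is finite when $M$ is compact. Indeed, homology (integral homology, for spectra) detects non-zero compact objects, and a Noetherian module has finite Goldie dimension.

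\begin{definition}
(a) Assume that $\cor$ is a field. A sheaf $F$ on a real analytic manifold is \emph{finite} if $\bigoplus_jH^j(K;F)$ is finite-dimensional for every compact subanalytic set $K$.

(b) A sheaf $F$ has \emph{compact restrictions} if, for all compact sets $K,K'$ with $K\subset\Int K'$, the map $\Gamma(K';F)\to\Gamma(K;F)$ factors through a compact object of $\shd$.
\end{definition}
Finite sheaves have compact restrictions, since a compact subanalytic set fits between $K$ and $K'$.

A sheaf on a complex manifold is \emph{weakly $\C$-constructible} if it is locally constant along the strata of a complex analytic stratification. It is \emph{$\C$-constructible} if moreover its stalks are compact. We identify a complex covector $\eta$ with the real covector $\re\eta$.

Let $\Sing(F)$ be the complement of the largest open set on which $F$ is locally constant. It is the projection of the non-zero part of the micro-support $\ms(F)$. We shall use the following results of~\cite{KS90}. Their proofs rest on the six operations and on the non-characteristic deformation lemma, and carry over to our coefficients by~\cite{RS18}; see also~\cite[\S2]{JT17}.

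\begin{itemize}
\item[(M1)] \cite[\S5.4]{KS90}. If $f$ is proper on the support of $F$, then every $\eta\in\ms(f_*F)$ satisfies $\eta\circ df_x\in\ms(F)$ for some $x$. The converse holds if $f$ is an embedding.

If $\eta\circ df$ never vanishes for non-zero $\eta\in\ms(G)$, then $\ms(f^{-1}G)$ is contained in the set of the $\eta\circ df$, $\eta\in\ms(G)$. Equality holds if $f$ is a submersion.

Let $Z$ be closed and convex, and let $N(Z)$ be the set of $(x;\eta)$ such that $\eta|_Z$ is minimal at $x$. If $\ms(F)\cap-N(Z)$ lies in the zero section, then $\ms(F_Z)\subset\ms(F)+N(Z)$.

\item[(M2)] \cite[Prop.~5.4.17]{KS90}. Let $\varphi$ be a real $C^1$-function whose sublevel sets meet the support of $F$ in compact sets. If $d\varphi\notin\ms(F)$ on $\varphi^{-1}([a,b])$, then $\Gamma(\{\varphi\leq b\};F)\simeq\Gamma(\{\varphi\leq a\};F)$.

\item[(M3)] \cite[Prop.~5.2.3]{KS90}. Let $E$ be a sheaf with compact support on $\R^N$, let $\gamma$ be a closed simplicial cone with non-empty interior, and let $\gamma^-$ be the open cone of covectors which are negative on $\gamma\setminus\{0\}$. Let $V$ be open. Assume that $\Gamma(a+\gamma;E)\to\Gamma(a'+\gamma;E)$ is an equivalence whenever $a,a'\in V$ and $a'\in a+\gamma$. Then $\ms(E)$ does not meet $V\times\gamma^-$. (The cut-off of $E$ has stalks $\Gamma(a+\gamma;E)$, so it is locally constant on $V$, and it agrees with $E$ microlocally on $\R^N\times\gamma^-$.)

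\item[(M4)] \cite[Th.~7.2.1]{KS90}. Let $K$ be a sheaf on a real or complex projective space. Its Radon transform $\mathrm{Rad}(K)$ is the sheaf on the dual space with stalk $\Gamma(H;K)$ at the hyperplane $H$. Off the zero sections, the Legendre transformation maps $\ms(K)$ bijectively onto $\ms(\mathrm{Rad}(K))$. In particular, $\Sing(\mathrm{Rad}(K))$ is the set of \emph{characteristic} hyperplanes, that is, those having a non-zero conormal vector in $\ms(K)$.

\item[(M5)] \cite[Th.~8.5.5]{KS90}. The micro-support of a weakly $\C$-constructible sheaf is a closed $\C^\times$-conic complex analytic isotropic set. Conversely, a sheaf whose micro-support lies in such a set is weakly $\C$-constructible.
\end{itemize}

\subsection{Generic hyperplanes for finite sheaves}
In this subsection $\cor$ is a field.

\begin{lemma}\label{le:baire}
Let $E$ be a sheaf on an open subset of $\R^N$ whose total cohomology on each compact convex polytope is finite-dimensional. Then $\Sing(E)$ is nowhere dense.
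\end{lemma}
\begin{proof}
(i) Replacing $E$ with $E_Q$ for a closed cube $Q$, we may assume that $E$ has compact support in $\R^N$. Fix $\gamma$ as in (M3) and set $d(a)=\dim H^*(a+\gamma;E)<\infty$.

The space $H^*(a_0+\gamma;E)$ is the colimit of the $H^*(b+\gamma;E)$ as $b$ tends to $a_0$ in $a_0-\Int\gamma$. Hence $H^*(b+\gamma;E)\to H^*(a_0+\gamma;E)$ is onto for such $b$ close to $a_0$. It follows that
\begin{equation}\label{eq:onto}
H^*(a+\gamma;E)\to H^*(a_0+\gamma;E)
\end{equation}
is onto for all $a$ in $V(a_0)=(b+\Int\gamma)\cap(a_0-\Int\gamma)$. This set is open, non-empty, and as close to $a_0$ as we wish. Therefore each set $\{d\geq j\}$ lies in the closure of its interior.

(ii) Let $O$ be a non-empty open set. If $d$ were unbounded on every non-empty open subset of $O$, the interior of each $\{d\geq j\}$ would be dense in $O$, and $d$ would be infinite somewhere by Baire's theorem. So we may shrink $O$ until $d|_O$ is bounded. Let $a_0$ be a point where $d|_O$ is maximal and take $V(a_0)\subset O$. Then~\eqref{eq:onto} is bijective for all $a\in V(a_0)$. By (M3), $\ms(E)$ misses $V(a_0)\times\gamma^-$.

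(iii) Apply (ii) successively to finitely many cones $\gamma$ such that the $\gamma^-$ cover all non-zero covectors.
\end{proof}

\begin{corollary}\label{cor:bertini}
Let $K$ be a sheaf on a real or complex projective space, with finite-dimensional total cohomology on each compact semialgebraic set. Then the non-characteristic hyperplanes form a dense open set.
\end{corollary}
\begin{proof}
Let $A$ be a compact convex polytope in an affine chart of the dual space. For each point $x$, the set $\{H\in A;\ x\in H\}$ is compact and convex. Hence $\Gamma(A;\mathrm{Rad}(K))\simeq\Gamma(\bigcup_{H\in A}H;K)$, which has finite-dimensional cohomology. Apply Lemma~\ref{le:baire} and (M4).
\end{proof}

\subsection{Direct images by polynomials}
Let $P$ be the vector space of polynomials on $\C^n$ of degree at most $3$ without constant term. Let $\iota\colon\C^n\to P^*$ be the embedding given by evaluation. Polynomials of degree at most $2$ take arbitrary values at three distinct points. Therefore
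\begin{equation}\label{eq:veronese}
\text{no three points of $\iota(\C^n)$ lie on a complex affine line.}
\end{equation}
Let $K$ be a sheaf with compact support on $\C^n$. Pull it back to $\C^n\times P$ and push it forward by $(x,h)\mapsto(h,h(x))$. We get a sheaf $K^\wedge$ on $P\times\C$ whose restriction to $\{h\}\times\C$ is $h_*K$.

Let $t$ be the coordinate on $\C$. Over $\{h\neq0\}$, the sheaf $K^\wedge$ is the inverse image of $\mathrm{Rad}(\iota_*K)$ by the submersion which sends $(h,t)$ to the hyperplane $\{\langle h,\cdot\rangle=t\}$ of the projective closure of $P^*$. By (M1) and (M4), the non-zero part of $\ms(K^\wedge)$ over $\{h\neq0\}$ is
\begin{equation}\label{eq:sshat}
\bigl\{\bigl(h,h(x);\,\tau(dt-\iota(x))\bigr);\ \tau\in\C^\times,\ (x;\tau\,dh(x))\in\ms(K)\bigr\}.
\end{equation}
Here $\iota(x)$ is regarded as a covector on $P$.

Let $P^*X$ be the complex projective cotangent bundle of $X$. A chart \emph{at} $p\in P^*X$ is a holomorphic chart in which $p=(0;[dx_n])$.

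\begin{lemma}\label{le:back}
Let $F$ be a sheaf on $X$. Assume that for each $p\in P^*X$ there are a chart at $p$, an open ball $B\ni0$ relatively compact in this chart, and $h_0\in P$ with $dh_0(0)=dx_n$, such that $(F_{\ol B})^\wedge$ is weakly $\C$-constructible near $(h_0,0)$. Then $F$ is weakly $\C$-constructible.
\end{lemma}
\begin{proof}
On $B\times(P\setminus\{0\})\times\C^\times$ consider the holomorphic maps
\[
a(x,h,\tau)=(x;\tau\,dh(x)),\qquad j(x,h,\tau)=\bigl(h,h(x);\tau(dt-\iota(x))\bigr).
\]
The first is a submersion and the second is an embedding. Both are $\C^\times$-equivariant, and they pull back the canonical $1$-forms to the same form. By~\eqref{eq:sshat},
\[
a^{-1}\ms(F)=j^{-1}\ms((F_{\ol B})^\wedge).
\]
By (M5), $\ms(F)$ is therefore complex analytic, $\C^\times$-conic and isotropic over a neighborhood of $p$. As $p$ is arbitrary, the union of $\ms(F)$ and the zero section is the cone over a closed analytic isotropic subset of $P^*X$, together with the zero section. Apply (M5) again.
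\end{proof}

The next lemma will allow us to discard the boundary of $B$.

\begin{lemma}\label{le:isolate}
Let $\cor$ be a field, $F$ a finite sheaf on an open subset $\Omega$ of $\C^n$, and $W\subset\Omega\setminus\{0\}$ a compact semialgebraic set. There is $h_0\in P$ with $dh_0(0)=dx_n$ such that $(F_W)^\wedge$ is locally constant near $(h_0,0)$.
\end{lemma}
\begin{proof}
The linear system spanned by $x_n$ and the monomials of degrees $2$ and $3$ defines an embedding $e$ of $\C^n\setminus\{0\}$ into a projective space. By Corollary~\ref{cor:bertini}, some member $h_0$ of this system, with coefficient $1$ on $x_n$, defines a hyperplane which is non-characteristic for $e_*F_W$. By (M1), this means that $(x;\tau\,dh_0(x))\notin\ms(F_W)$ whenever $h_0(x)=0$ and $\tau\neq0$. Now use~\eqref{eq:sshat}.
\end{proof}

\section{Families of sheaves on the complex line}\label{sect:analytic}
Let $U\subset\C^m$ be an open ball and $D\subset\C$ an open disc, both centered at $0$, with coordinates $\xi$ and $t$. For a sheaf $G$ on $U\times D$, set $G_\xi=G|_{\{\xi\}\times D}$. Call a sheaf on $D$ \emph{good} if its singular set misses a dense set of horizontal lines and a dense set of vertical lines.

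\begin{theorem}[The analyticity lemma]\label{th:core}
Let $G$ be a sheaf on $U\times D$. We assume
\begin{itemize}
\item[\rm(a)] there is a bounded set $Z\subset\C^m$, with no three points on a complex affine line, such that every covector of $\ms(G)$ has the form $\tau(dt-\langle z,d\xi\rangle)$ with $\tau\in\C$ and $z\in Z$,
\item[\rm(b)] $G_\xi$ is good for a dense set of $\xi\in U$,
\item[\rm(c)] $G_0$ has compact restrictions.
\end{itemize}
Then $G$ is weakly $\C$-constructible in a neighborhood of $(0,0)$.
\end{theorem}

\subsection{Comparing the members of the family}
Here only (a) is used. Fix $C>\sup_{z\in Z}|z|$. A \emph{pair} $\Pi=(A,B)$ consists of non-empty compact convex sets $B\subset A\subset D$. We write $A^d$ for the closed $d$-neighborhood of $A$, and $\Pi^d=(A^d,B^d)$.

\begin{lemma}\label{le:transport}
Let $\xi,\xi'\in U$ and let $d>0$ satisfy $d\geq C|\xi-\xi'|$. Let $\Pi,\Pi',\Pi'',\Pi'''$ be pairs with $\Pi^d\subset\Pi'\subset\Pi''$ and $(\Pi'')^d\subset\Pi'''$. Then the restriction $\Gamma(\Pi''';G_\xi)\to\Gamma(\Pi;G_\xi)$ factors through the restriction $\Gamma(\Pi'';G_{\xi'})\to\Gamma(\Pi';G_{\xi'})$.
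\end{lemma}
\begin{proof}
(i) We may assume $\xi\neq\xi'$. Let $A,A'\subset D$ be compact convex sets with $A^d\subset A'$, and let $Y$ be the convex hull of $(\{\xi\}\times A')\cup(\{\xi'\}\times A)$. We claim that
\begin{equation}\label{eq:tube}
\Gamma(Y;G)\xrightarrow{\ \sim\ }\Gamma(A';G_\xi).
\end{equation}
Let $G'$ be the inverse image of $G$ by $(s,t)\mapsto(\xi+s(\xi'-\xi),t)$, with $s$ real, and regard $Y$ as a subset of $[0,1]\times D$. Denote covectors by $(\sigma,\tau)$. By (a) and (M1), the non-zero covectors of $\ms(G')$ satisfy $|\sigma|<d|\tau|$. Since $A^d\subset A'$, the covectors of $N(Y)$ over $\{s>0\}$ satisfy $\sigma\leq-d|\tau|$. By (M1), the direct image of $G'_Y$ on the $s$-line has its micro-support in $\{\sigma\leq0\}$ over $\{s>0\}$. By (M2), $\Gamma(Y;G')\simeq\Gamma(Y\cap\{s\leq\varepsilon\};G')$ for all $\varepsilon>0$. Letting $\varepsilon$ tend to $0$ gives~\eqref{eq:tube}.

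(ii) Let $Y_1$ be the pair of convex hulls formed from $\{\xi\}\times\Pi'''$ and $\{\xi'\}\times\Pi''$. Let $Y_2\subset Y_1$ be the one formed from $\{\xi'\}\times\Pi'$ and $\{\xi\}\times\Pi$. By (i), used also with $\xi$ and $\xi'$ exchanged, we have
\[
\Gamma(\Pi''';G_\xi)\simeq\Gamma(Y_1;G)\to\Gamma(Y_2;G)\simeq\Gamma(\Pi';G_{\xi'}).
\]
This map factors through $\Gamma(\Pi'';G_{\xi'})$. Its composite with the restriction from $Y_2$ to $\{\xi\}\times\Pi$ is the map in the statement.
\end{proof}

\begin{corollary}\label{cor:dense}
Let $U'\subset U$ and $D'\subset D$ be open. If $G_\xi$ is locally constant on $D'$ for a dense set of $\xi\in U'$, then $G$ is locally constant on $U'\times D'$.
\end{corollary}
\begin{proof}
Let $\xi\in U'$, let $A\subset D'$ be a closed disc, and let $\Pi=(A,\{b\})$ with $b\in A$. By Lemma~\ref{le:transport}, the map $\Gamma(\Pi^{2d};G_\xi)\to\Gamma(\Pi;G_\xi)$ factors through $0$ for all small $d$. Its target is the colimit of its sources and $\shd$ is compactly generated, so the target vanishes. Thus every $G_\xi$ is constant on $A$, and $G$ is locally an inverse image from $U'$. Hence $\tau=0$ on its micro-support, which lies in the zero section by (a).
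\end{proof}

\subsection{Counting singular points}
We now show that the contributions of distinct singular points of a good sheaf cannot cancel. Rectangles are closed, with horizontal and vertical sides. Let $Q(t_0,r)$ be the square with center $t_0$ and side $2r$. Assume $Q(t_0,6r)\subset D$. For $0\leq u\leq1$ define $\Pi_u=(A_u,B_u)$ by
\[
A_u=Q(t_0,(4+u)r),\qquad B_u=A_u\cap\{\re(t-t_0)\leq(u-3)r\}.
\]
For $u<u'$, the pair $\Pi_{u'}$ contains the $(u'-u)r$-neighborhood of $\Pi_u$.

\begin{lemma}\label{le:count}
Let $E$ be a good sheaf on $D$. If $\Gamma(\Pi_1;E)\to\Gamma(\Pi_0;E)$ factors through an object $M$, then $\Sing(E)$ has at most $\ell(M)$ points in $Q(t_0,r)$.
\end{lemma}
\begin{proof}
(i) Call a horizontal or vertical line \emph{regular} if it misses $\Sing(E)$, and call a rectangle regular if its sides lie on regular lines. For a regular rectangle $R$, set $\Phi(R)=\Gamma(R,\{b\};E)$, where $b\in R$ lies on a regular line. Up to equivalence, we may move $b$ along regular lines or replace it with a segment of such a line. This is compatible with restriction to any rectangle containing the path or the segment.

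Suppose that a regular line cuts $R$ into $R_1$ and $R_2$. Taking $R_1\cap R_2$ as the base segment, Mayer--Vietoris gives
\begin{equation}\label{eq:split}
\Phi(R)\xrightarrow{\ \sim\ }\Phi(R_1)\oplus\Phi(R_2).
\end{equation}
Cutting four times, we see that $\Phi(R)\to\Phi(R')$ has a section for all regular rectangles $R'\subset R$.

If $\Phi(R)=0$, it follows that $\Gamma(R;E)\simeq\Gamma(R';E)$ for all such $R'$. These rectangles give a neighborhood basis at each interior point of $R$, so $E$ is constant on $\Int R$. Hence $\Phi(R)\neq0$ whenever $R$ contains a singular point. Finitely many points can be separated by regular lines. By~\eqref{eq:split}, $R$ therefore contains at most $\ell(\Phi(R))$ singular points.

(ii) Assume $t_0=0$. Choose regular rectangles $A',A''$ with
\[
Q(0,3r)\subset A'\subset A_0,\qquad A_1\subset A''\subset Q(0,6r),
\]
and a regular line $\{\re t=s\}$ with $-2r<s<-r$. Let $R'$ and $R''$ be the parts of $A'$ and $A''$ to the right of this line, and let $B''\supset B_1$ be the part of $A''$ to its left. Let $b\in B_0$ be the lower left corner of $A'$, and let $I\subset B''$ be the segment joining $b$ to the lower left corner of $R'$. Omitting $E$ from the notation, consider
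\[
\Phi(R'')\simeq\Gamma(A'',B'')\to\Gamma(\Pi_1)\to\Gamma(\Pi_0)\to\Gamma(R'\cup I,\{b\})\simeq\Gamma(R'\cup I,I)\simeq\Phi(R').
\]
The composite is the restriction map, which has a section by (i). So $\Phi(R')$ is a retract of $M$. Since $R'\supset Q(0,r)$, the result follows from (i).
\end{proof}

\subsection{Proof of the analyticity lemma}
\begin{proof}[Proof of Theorem~\ref{th:core}]
Set $T=\Sing(G)$ and let $T_\xi\subset D$ be its fiber over $\xi$.

\medskip\noindent
(Step I: $T_\xi$ is Lipschitz in $\xi$.) Let $\xi'\in U$ and assume that $\Sing(G_{\xi'})$ misses $Q(t_0,6r)\subset D$. Then $\Gamma(\Pi_{1/2};G_{\xi'})=0$. By Lemma~\ref{le:transport}, the map $\Gamma(\Pi_1;G_\xi)\to\Gamma(\Pi_0;G_\xi)$ factors through $0$ when $2C|\xi-\xi'|<r$. If moreover $G_\xi$ is good, it has no singular point in $Q(t_0,r)$, by Lemma~\ref{le:count}. By (b) and Corollary~\ref{cor:dense}, the set $T$ misses $\{2C|\xi-\xi'|<r\}\times\Int Q(t_0,r)$.

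In other words, provided that $Q(t_0,6r)\subset D$,
\begin{equation}\label{eq:lip}
t_0\in T_\xi\ \text{ and }\ r>2C|\xi-\xi'|\quad\Longrightarrow\quad\Sing(G_{\xi'})\cap Q(t_0,6r)\neq\emptyset.
\end{equation}
Taking $\xi'=\xi$, we get $T_\xi=\Sing(G_\xi)$ for all $\xi$.

\medskip\noindent
(Step II: $T_\xi$ has boundedly many points.) Take $t_0=0$ and fix a small $r$. By (c), the restriction of sections of $G_0$ from $A_{3/4}$ to $A_{1/2}$ factors through a compact object $M'$. Similarly, the restriction from $B_{1/2}$ to $B_{1/4}$ factors through a compact object $M''$. Hence $\Gamma(\Pi_{3/4};G_0)\to\Gamma(\Pi_{1/4};G_0)$ factors through the fiber $M$ of
\[
M'\to\Gamma(A_{1/2};G_0)\to\Gamma(B_{1/2};G_0)\to M'',
\]
and $M$ is compact. By Lemmas~\ref{le:transport} and~\ref{le:count}, $T_\xi$ has at most $\ell(M)$ points in $\Int Q(0,r)$ whenever $4C|\xi|<r$ and $G_\xi$ is good. The bound holds without the last assumption, because by~\eqref{eq:lip} distinct points of $T_\xi$ persist in all nearby fibers.

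Choose a square $R_0\subset\Int Q(0,r)$ centered at $0$ whose boundary misses $T_0$. Shrink $U$ so that the bound holds on $U$ and $T$ misses $U\times\partial R_0$. From now on $T$ stands for $T\cap(U\times R_0)$, and we may assume that it is not empty. By~\eqref{eq:lip}, all its fibers are non-empty and $\xi\mapsto T_\xi$ is locally Lipschitz for the Hausdorff distance.

\medskip\noindent
(Step III: the stalks along $T$.) Let $U'\subset U$ be a ball and $R\subset R_0$ a square such that $T$ misses $U'\times\partial R$. By (a), the micro-support of $G_{U'\times R}$ over $U'$ contains no non-zero covector with $\tau=0$. By (M1), the direct image of this sheaf on $U'$ is constant. If $\xi\in U'$ is such that $T_\xi\cap R$ is a single point $t$, we obtain
\begin{equation}\label{eq:stalk}
\Gamma(U'\times R;G)\xrightarrow{\ \sim\ }\Gamma(R;G_\xi)\xrightarrow{\ \sim\ }G_{(\xi,t)}.
\end{equation}

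\medskip\noindent
(Step IV: the Cauchy--Riemann equations.) Let $N$ be the maximal cardinality of the $T_\xi$, and let $U_0$ be the open set where it is attained. Locally over $U_0$, the set $T$ is a disjoint union of graphs of Lipschitz functions $g_1,\dots,g_N$. Let $g$ be one of them and let $\xi_0$ be a point where $g$ is differentiable. Set $w_0=(\xi_0,g(\xi_0))$.

Choose a neighborhood $U'\times R$ of $w_0$ as in Step III, in which $T$ is the graph of $g$. For $w\in(U'\times R)\setminus T$, the map $\Gamma(U'\times R;G)\to G_w$ is not an equivalence. Otherwise it would be one for all such $w$, since the complement of the graph is connected, and $G$ would be constant on $U'\times R$ by~\eqref{eq:stalk}.

Let $\tau\in\C^\times$. The real linear form $\eta=\re(\tau(dt-dg(\xi_0)))$ satisfies $\eta(w-w_0)=o(|w-w_0|)$ on $T$. Adding a suitable function of $|w-w_0|$, we find a $C^1$-function $\varphi$ with $\varphi(w_0)=0$, $d\varphi(w_0)=\eta$ and $\varphi\geq0$ on $T$ near $w_0$. Near $w_0$, the sheaf $G$ is constant on the half-space $\{\varphi<0\}$. By~\eqref{eq:stalk}, $(\Gamma_{\{\varphi\geq0\}}G)_{w_0}$ is the fiber of $\Gamma(U'\times R;G)\to G_w$ for a point $w$ of this half-space. It is non-zero, so $(w_0;\eta)\in\ms(G)$.

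As a complex covector, $\eta$ equals $\tau(dt-\langle z_\tau,d\xi\rangle)$ with
\[
z_\tau=\frac{\partial g}{\partial\xi}(\xi_0)+\frac{\bar\tau}{\tau}\;\ol{\frac{\partial g}{\partial\bar\xi}(\xi_0)}.
\]
All the points $z_\tau$ belong to $Z$, and they lie on one complex affine line. By (a), this forces $\bar\partial g(\xi_0)=0$. Thus $g$ is Lipschitz and $\bar\partial g=0$ almost everywhere, so $g$ is holomorphic.

\medskip\noindent
(Step V: the stratification.) Set $\delta=\prod_{i\neq j}(g_i-g_j)$ on $U_0$ and $\delta=0$ elsewhere. This function is continuous, since two points of $T_\xi$ come together when $\xi$ approaches $U\setminus U_0$. It is holomorphic off its zero set, hence holomorphic by Rad\'o's theorem. So $U\setminus U_0$ is a proper analytic subset. The bounded holomorphic coefficients of $\prod_i(t-g_i(\xi))$ extend across it. By continuity, $T$ is the zero set of the resulting polynomial.

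Let $T^j$ be the set of $(\xi,t)\in T$ such that $T_\xi$ has exactly $j$ points. It is a difference of analytic sets. Each point of $T^j$ has a neighborhood $U'\times R$ as in Step III such that $T_\xi\cap R$ is a single point whenever $\xi\in U'$ and $T_\xi$ has $j$ points. By~\eqref{eq:stalk}, $G$ is locally constant on $T^j$. It is also locally constant off $T$. It remains to refine this partition of $U\times\Int R_0$ to a stratification.
\end{proof}

\section{Criteria for constructibility}\label{sect:criteria}
We apply Theorem~\ref{th:core} to $G=(F_{\ol B})^\wedge$ on a small neighborhood $U\times D$ of $(h_0,0)$ in $P\times\C$, with $\xi=h-h_0$. We write $G_h=h_*F_{\ol B}$. Hypothesis (a) always holds, with $Z=\iota(\ol B)$, by~\eqref{eq:veronese} and~\eqref{eq:sshat}. In view of Lemma~\ref{le:back}, $F$ is weakly $\C$-constructible as soon as, in a chart at each $p$, we can choose $B$ and $h_0$ so that (b) and (c) hold.

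If $F$ is finite, then so is $G_{h_0}$, which gives (c), and the stalks of $F$ are compact. In that case only (b) has to be checked.

\subsection{Sheaves with complex conic micro-support}

\begin{theorem}[The conicity criterion]\label{th:conic}
Let $\cor$ be a field and let $F$ be a sheaf on a complex manifold $X$. Then $F$ is $\C$-constructible if and only if $F$ is finite and $\ms(F)$ is $\C^\times$-conic.
\end{theorem}
\begin{proof}
The necessity is classical~\cite[\S\S8.4, 8.5]{KS90}. We prove the converse.

(i) In a chart at $p$, take a small ball $B=\{|x|<r\}$. Choose $h_0$ by Lemma~\ref{le:isolate} for the shell $W=\{r/2\leq|x|\leq r\}$, and take $U\times D$ on which $(F_W)^\wedge$ is locally constant. The sheaves $F_{\ol B}$ and $F_W$ agree near $\partial B$. Hence the points of $\partial B$ do not contribute to~\eqref{eq:sshat} over $U\times D$.

Let $h\in U$ and let $t\in D$ be a singular point of $G_h$. There are then $x\in B$ and $\tau\neq0$ with $h(x)=t$ and $(x;\tau\,dh(x))\in\ms(F)$. By hypothesis, this holds for every $\tau$. Taking $\tau=1$ and $\tau=-i$, we find that the real hyperplanes
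\[
\{\re\langle h,\cdot\rangle=\re t\},\qquad\{\re\langle-ih,\cdot\rangle=\operatorname{Im}t\}
\]
of $P^*$ are both characteristic for $\iota_*F_{\ol B}$.

(ii) Apply Corollary~\ref{cor:bertini} in the real projective closure of $P^*$. The couples $(h,s)$ such that $\{\re\langle h,\cdot\rangle=s\}$ is non-characteristic form a dense open subset of $(P\setminus\{0\})\times\R$. By the Kuratowski--Ulam theorem, for a residual set of $h$, the fibers of this open set over $h$ and over $-ih$ are dense in $\R$. By (i), $G_h$ is good on $D$ for all such $h\in U$. This proves (b).
\end{proof}

\subsection{Perverse sheaves}
We use the middle perversity, normalized so that $\cor_X[n]$ is perverse. An open subset of $\C^n$ is called polynomially convex if it contains the polynomial hull of each of its compact subsets.

\begin{theorem}[The vanishing criterion]\label{th:perv}
Let $\cor$ be a field and let $F$ be a sheaf on a complex manifold $X$. Then $F$ is $\C$-constructible and perverse if and only if $F$ is finite and, in every holomorphic chart,
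\begin{itemize}
\item[\rm(A)] $H^j(K,L;F)=0$ for $j>0$ and all polynomially convex compact sets $L\subset K$,
\item[\rm(B)] $H^j_c(V\setminus V';F)=0$ for $j<0$ and all polynomially convex open sets $V'\subset V$.
\end{itemize}
\end{theorem}
\begin{proof}
In (i)--(iii) we assume that $F$ is finite and satisfies (A) and (B).

(i) In a chart at $p$, take a small ball $B$ centered at $0$. Choose $h_0$ by Lemma~\ref{le:isolate} for $W=\partial B$, and take $U\times D$ on which $(F_{\partial B})^\wedge$ is locally constant. Fix $h\in U$ and a real basis $e_1,e_2$ of $\C$. A \emph{cell} is a half-open parallelogram
\[
R=\{a+ue_1+ve_2;\ 0\leq u<u_0,\ 0\leq v<v_0\}
\]
whose closure lies in $D$. We claim that $\Gamma_c(R;G_h)$ is concentrated in degree $0$.

The compact sets $\ol R$ and $\ol R\setminus R$ are polynomially convex in $\C$. Hence so are $K=\ol B\cap h^{-1}(\ol R)$ and $L=\ol B\cap h^{-1}(\ol R\setminus R)$ in $\C^n$. Therefore $\Gamma_c(R;G_h)\simeq\Gamma(K,L;F)$ has finite-dimensional cohomology, which lies in degrees $\leq0$ by (A).

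A constant sheaf on $R$ has no cohomology with compact supports. Since $h_*F_{\partial B}$ is locally constant on $D$, we also have $\Gamma_c(R;G_h)\simeq\Gamma_c(B\cap h^{-1}(R);F)$. Write $R=O\setminus O'$, where $O$ is an open parallelogram and $O'\subset O$ is an open L-shaped region along the two closed sides of $R$. Both $O$ and $O'$ are simply connected. Hence $V=B\cap h^{-1}(O)$ and $V'=B\cap h^{-1}(O')$ are polynomially convex. By (B), $\Gamma_c(R;G_h)$ lies in degrees $\geq0$.

(ii) Set $\nu(R)=\dim H^0_c(R;G_h)$. By (i) and the long exact sequence, $\nu$ is additive when a cell is cut into two cells. Call $t\in D$ an \emph{atom} if every neighborhood of $t$ contains a cell with $\nu>0$. Since $\nu$ is additive with values in the non-negative integers, the interior of a cell $R$ contains at most $\nu(R)$ atoms.

Let $t$ be a point which is not an atom. Choose a cell $R$ with $t\in\Int R$ and $\nu(R)=0$, and let $\gamma$ be the cone spanned by $e_1,e_2$. For every $a$, the set $(a+\gamma)\cap R$ is empty or is a cell. So $\Gamma(a+\gamma;(G_h)_R)=0$. By (M3), $\ms(G_h)$ has no covector in $\gamma^-$ at $t$.

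Now use three bases such that the three sectors $\gamma^-$ cover all non-zero covectors. We find that $\Sing(G_h)$ is discrete in $D$. So (b) holds, and $F$ is $\C$-constructible.

(iii) Let $(x_0;\eta)$ be a generic point of $\ms(F)$. Let $f$ be a polynomial with $f(x_0)=0$ whose differential meets $\ms(F)$ transversally at $(x_0;\eta)$. Let $B'$ be a small ball centered at $x_0$ and let $\varepsilon>0$ be much smaller than its radius. The vanishing cycles of $F$ for $f$ at $x_0$ are
\[
\Gamma(\ol{B'},\ol{B'}\cap\{\re f\leq-\varepsilon\};F),
\]
and they lie in degrees $\leq0$ by (A). Those of the Verdier dual $\mathrm{D}F$ are dual to $\Gamma_c(B'\cap\{\re f\geq-\varepsilon\};F)$, so they lie in degrees $\leq0$ by (B). Vanishing cycles commute with duality. Hence they are concentrated in degree $0$, and $F$ is perverse by~\cite[Th.~10.3.12]{KS90}.

(iv) Conversely, let $F$ be perverse. It is finite. We recall the classical Morse-theoretic proof of (A). There are smooth plurisubharmonic exhaustion functions $\psi_K,\psi_L\geq0$ on $\C^n$ with zero sets $K$ and $L$~\cite[Th.~1.3.8]{St07}. Take $b>\max_K\psi_L$, a small $a>0$ and a large $\lambda$. Let $\varphi$ be a small generic strictly plurisubharmonic perturbation of $\psi_L+\lambda\psi_K$. The couples $(\{\varphi\leq b\},\{\varphi\leq a\})$ obtained in this way form a neighborhood basis of $(K,L)$. The relative cohomology of each is an iterated extension of finitely many Morse groups of $F$ for $\varphi$. These lie in degrees $\leq0$, as shown in the proof of~\cite[Th.~10.3.8]{KS90}. Passing to the colimit gives (A).

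For (B), exhaust $V$ and $V'$ by polynomially convex compact sets $K_i\supset L_i$. Then $\Gamma_c(V\setminus V';F)$ is the colimit of the duals of the $\Gamma(K_i,L_i;\mathrm{D}F)$. Apply (A) to $\mathrm{D}F$.
\end{proof}

\begin{remark}
Let $\cor=\C$. By the Riemann--Hilbert correspondence, a finite sheaf satisfying (A) and (B) is the de Rham complex of a regular holonomic module.
\end{remark}

\subsection{The size of the micro-support}
We return to general $\shd$. Let $\Sigma(F)\subset P^*X$ be the image of the non-zero part of $\ms(F)$. It is a closed subset of a manifold of real dimension $4n-2$. Let $\cH^s$ be the $s$-dimensional Hausdorff measure. We need three facts about $C^\infty$-maps, for which see~\cite[2.10.45, 2.10.25, 3.4.3]{Fe69}.
\begin{itemize}
\item[(H1)] The preimage of an $\cH^s$-null set by a submersion with $d$-dimensional fibers is $\cH^{s+d}$-null.
\item[(H2)] An $\cH^{s+d}$-null set meets almost every fiber of a map to a $d$-manifold in an $\cH^s$-null set. (For $s=0$, this intersection is empty.)
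\item[(H3)] The image of the set where a map has rank at most $s$ is $\cH^{s+1}$-null.
\end{itemize}

\begin{theorem}[The measure criterion]\label{th:measure}
Let $F$ be a sheaf with values in $\shd$ on a complex manifold $X$ of dimension $n$. Then $F$ is $\C$-constructible if and only if $F$ has compact restrictions and $\cH^{2n-1}(\Sigma(F))=0$.
\end{theorem}
\begin{proof}
If $F$ is $\C$-constructible, then $\Sigma(F)$ is analytic of real dimension at most $2n-2$. By triangulation, the sections of $F$ on a compact subanalytic set form a compact object. This gives the necessity.

For the converse, it is enough to show that $F$ is weakly $\C$-constructible. Indeed, the restrictions between small concentric balls are then equivalences, so each stalk is a retract of a compact object.

(i) Work in a chart at $p$ and fix a small $r_0$. Let $S$ be a small neighborhood of $(x_n,0,r_0)$ in the space of triples $(h,c,r)$ with $h\in P$, $dh(0)=dx_n$, $c\in\C^n$ and $r>0$. Set $\rho(x)=|x-c|^2$. For such triples, $dh$ does not vanish on the ball $\{\rho\leq r^2\}$, and $dh$ and $\partial\rho$ are linearly independent on $\{h=0,\ \rho=r^2\}$. We claim that for almost every triple,
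\begin{equation}\label{eq:nonchar}
(x;[\lambda\,dh+\mu\,\partial\rho])\notin\Sigma(F)\quad\text{if } h(x)=0,\ \rho(x)=r^2,\ [\lambda:\mu]\in\PP^1(\C).
\end{equation}
For $n=1$ there is no such $x$, so assume $n\geq2$. Let $I$ be the manifold of all $(h,c,r,x,[\lambda:\mu])$ as in~\eqref{eq:nonchar}. Its dimension is $\dim S+2n-1$. The map $I\to P^*X$ given by the left side of~\eqref{eq:nonchar} is a submersion. To see this, note that $x\neq0$, so that the monomials of degrees $2$ and $3$ realize all $1$-jets at $x$. The point $x$ may therefore move freely, $h$ and $r$ being adjusted. Now fix $x$. If $\lambda\neq0$, we may vary $dh(x)$ arbitrarily. If $\lambda=0$, we may vary $\partial\rho(x)$ arbitrarily by moving $c$.

By (H1), the preimage of $\Sigma(F)$ in $I$ is $\cH^{\dim S}$-null. The claim follows from (H2).

(ii) Choose a triple $(h_0,c,r)$ satisfying~\eqref{eq:nonchar} and let $B=\{\rho<r^2\}$. By compactness, \eqref{eq:nonchar} remains true on $\{h=t,\ \rho=r'^2\}$ for $(h,t)$ in a small neighborhood $U\times D$ of $(h_0,0)$ in $P\times\C$ and $r'$ close to $r$. At the points of $\partial B\cap\{h=t\}$, (M1) gives $\ms(F_{\ol B})\subset\ms(F)+\R\,d\rho$, and this set contains no non-zero multiple of $dh$. By~\eqref{eq:sshat}, the singular set of $G_h$ in $D$ is contained in the image by $h$ of
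\[
\{x\in B;\ (x;[dh(x)])\in\Sigma(F)\}.
\]
The map $(h,x)\mapsto(x;[dh(x)])$ is a submersion on $U\times B$. By (H1) and (H2), the set above is $\cH^1$-null for almost every $h$. For such $h$, the sheaf $G_h$ is good on $D$. This proves (b).

(iii) Let $B'$ be a slightly larger ball with the same center. For $t\in D$, condition~\eqref{eq:nonchar} and (M1) show that $d\rho$ is not in the micro-support of $F|_{\{h_0=t\}}$ over $\ol{B'}\setminus B$. By (M2), the map $h_{0*}F_{\ol{B'}}\to h_{0*}F_{\ol B}$ is an equivalence on $D$. For compact sets $A,A'\subset D$ with $A\subset\Int A'$, the restriction map of $G_{h_0}$ is thus identified with
\[
\Gamma(\ol{B'}\cap h_0^{-1}(A');F)\to\Gamma(\ol B\cap h_0^{-1}(A);F).
\]
It factors through a compact object by hypothesis. This proves (c).
\end{proof}

\begin{corollary}\label{cor:maps}
Let $f\colon M\to X$ be a proper $C^\infty$-map from a real manifold to a complex manifold. Assume that $df(T_yM)$ is a complex subspace of $T_{f(y)}X$ for every $y\in M$. Let $\mathbf{1}_M$ be the constant sheaf with value $\cor$, or with value the sphere spectrum. Then $f_*\mathbf{1}_M$ is $\C$-constructible.

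In particular, $f(M)$ is a complex analytic set, and the integral \v{C}ech cohomology of the fibers of $f$ is finitely generated and locally constant along a complex analytic stratification of $X$.
\end{corollary}
\begin{proof}
(i) Let $K,K'\subset X$ be compact with $K\subset\Int K'$. A compact manifold with boundary fits between $f^{-1}(K)$ and $f^{-1}(K')$. Hence $f_*\mathbf{1}_M$ has compact restrictions.

(ii) Let $\theta\colon M\times_XT^*X\to T^*X$ be the projection, and let $\beta$ be the inverse image by $\theta$ of the real canonical $1$-form. The zero set of $\beta$ is $Y=\{(y,\eta);\ \re\eta\circ df_y=0\}$. By (M1), $\ms(f_*\mathbf{1}_M)\subset\theta(Y)$.

We show that $\theta(Y\cap N)$ is $\cH^{2n+1}$-null for every submanifold $N$ of $M\times_XT^*X$, by induction on $\dim N$. Write $\beta|_N=\sum s_i\,du_i$ in local coordinates. The $s_i$ vanish on $Y\cap N$. The points of $Y\cap N$ at which some $ds_i$ is non-zero lie on countably many hypersurfaces of $N$, to which the induction hypothesis applies. At the other points of $Y\cap N$ we have $d\beta|_N=0$. There the differential of $\theta|_N$ has isotropic image, hence rank at most $2n$, and (H3) applies.

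(iii) Thus $\theta(Y)$ is $\cH^{2n+1}$-null. By hypothesis it is $\C^\times$-conic. Off the zero section it is therefore locally the product of $\C^\times$ and of its image in $P^*X$. By (H2), this image is $\cH^{2n-1}$-null. Apply Theorem~\ref{th:measure}. The last assertions are the case $\cor=\mathbb{Z}$.
\end{proof}

\begin{remark}
The hypothesis of Corollary~\ref{cor:maps} holds for every proper pseudo-holomorphic map from an almost complex manifold to $X$. The almost complex structure need be neither integrable nor real analytic.
\end{remark}

\begin{remark}
Two examples on $X=\C$ show the role of the hypotheses.

(i) Let $Y=\{0\}\cup\{1/j;\ j\geq1\}$. The sheaf $\cor_Y$ has $\C^\times$-conic micro-support and satisfies (A) and (B), and $\Sigma(\cor_Y)$ is countable. It is not constructible. So finiteness cannot be omitted from any of the three criteria.

(ii) The sheaf $\cor_\R[1]$ is finite and is not $\C$-constructible. It satisfies (A) for $L=\emptyset$ and (B) for $V'=\emptyset$, so Theorem~\ref{th:perv} needs the relative form of the vanishing conditions. Moreover $\Sigma(\cor_\R)=\R$ has locally finite $\cH^1$-measure, so zero measure cannot be replaced with locally finite measure in Theorem~\ref{th:measure}.
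\end{remark}

\end{document}
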